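\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Am}{\mathrm{Am}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cat}{\mathsf{cat}}
\DeclareMathOperator{\hgt}{\mathsf{ht}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Heights of Berstein classes and degree-one maps]{On heights of relative Berstein classes and the failure of monotonicity under degree-one maps}
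\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Espinosa Baro and Mescher proved that the $\FF$-category of a complex of dimension $n\geq 3$ is maximal if and only if the $n$-th power of the Berstein class relative to $\FF$ is non-zero. We extend this to lower powers: if the $k$-th power vanishes and $k\geq3$, then the $\FF$-category is at most $n-\lfloor (n+1)/(k+1)\rfloor$. We show that this estimate is optimal up to a logarithmic factor, and that the amenable category of a finite aspherical complex can exceed the height of the Berstein class by any amount. We then show that a map of degree one between closed manifolds can raise the amenable category in every dimension $n\geq4$ and the Lusternik--Schnirelmann category in every dimension $n\geq 5$. Both ranges are best possible. This answers a question of Capovilla, L\"oh and Moraschini and disproves Rudyak's conjecture.
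\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Open covers and Berstein classes}
Let $X$ be a connected CW complex and let $\FF$ be a family of subgroups of $G=\pi_1(X)$. The $\FF$-category $\cat_\FF(X)$ of P.~Capovilla, C.~L\"oh and M.~Moraschini \cite{CLM} is the least $k$ such that $X$ is covered by $k+1$ open sets whose fundamental groups map into members of $\FF$. It is bounded above by the Lusternik--Schnirelmann (LS) category $\cat(X)$. The family of amenable subgroups gives the amenable category $\cat_\Am(X)$.

In \cite{EM}, A.~Espinosa Baro and S.~Mescher introduced a Berstein class $\omega_\FF\in H^1(X;I_\FF)$ relative to $\FF$. Its \emph{height}
$$\hgt_\FF(X):=\sup\{k\geq 0\mid \omega_\FF^k\neq0\}$$
is a lower bound for $\cat_\FF(X)$. Their maximality theorem \cite[Theorem 5.4]{EM} states that for $n=\dim X\geq3$,
$$\cat_\FF(X)=n\quad\Leftrightarrow\quad\hgt_\FF(X)=n.$$
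It leaves open how the two invariants are related below the top value.

The best one could hope for is that $\hgt_\FF(X)=\cat_\FF(X)$ for all aspherical $X$, as is the case for the trivial family. If $\FF$ consists of the subgroups of the kernel of an epimorphism, the two numbers are its cohomological dimension and its LS category, and these can differ. Examples with difference one are due to T.~Goodwillie, to A.~Dranishnikov and N.~Kuanyshov \cite{DK} and to A.~De Saha and Dranishnikov \cite{DD}. Kuanyshov \cite{Kua} gave examples with infinite difference between finite groups. None of these examples concerns amenable category.

\subsection*{Maps of degree one}
Heights are monotone under maps of degree one, so any comparison of height and category bears on the following problems.

\begin{question}
Let $M\to N$ be a map of degree one between closed connected oriented $n$-manifolds.
\begin{enumerate}[a)]
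\item {\upshape(Rudyak \cite{Rud99}, see \cite[Open Problem 2.48]{CLOT})} Is $\cat(M)\geq\cat(N)$?
\item {\upshape(Capovilla, L\"oh and Moraschini \cite[Question 6.3]{CLM})} Is $\cat_\Am(M)\geq\cat_\Am(N)$?
\end{enumerate}
\end{question}

A positive answer to a) is known as Rudyak's conjecture. Y.~Rudyak proved it for $n\leq4$ in \cite{Rud17}, and further cases are treated in \cite{Rud99}, \cite{DS} and \cite{DKun}. Question b) has a positive answer for $n\leq3$ by \cite{CLM}, for $\cat_\Am(N)=n$ by \cite[Corollary 6.12]{EM}, and for geometric $4$-manifolds and their connected sums by Capovilla, A.~Casali and C.~Neofytidis \cite{CCN}.

\subsection*{Main results}
Our first result contains the maximality theorem as the case $k=n$.

\begin{theorem*}[Theorem \ref{thm:main}]
Let $X$ be a connected CW complex of dimension $n$ and let $k\geq3$. If $\omega_\FF^k=0$, then
$$\cat_\FF(X)\leq n-\Big\lfloor\frac{n+1}{k+1}\Big\rfloor.$$
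Equivalently, $\cat_\FF(X)<(d+1)k$, where $d=n-\cat_\FF(X)$.
\end{theorem*}

For instance, if $n\geq7$ and $\cat_\FF(X)=n-1$, then $\hgt_\FF(X)\geq\lceil n/2\rceil-1$. The next result shows that this is sharp to within one, and that in general the factor $d+1$ cannot be replaced by a function in $o(d/\log d)$.

\begin{theorem*}[Proposition \ref{prop:codim1} and Theorem \ref{thm:sharp}]\leavevmode
\begin{enumerate}[a)]
\item For each $n\geq4$ there is a closed $n$-manifold $N$ with $\cat_\Am(N)=n-1$ and $\hgt_\Am(N)\leq\lceil n/2\rceil$.
\item For each $s\geq1$ there is a $d\leq2s(1+\log_2s)$ such that, for all $h\geq d+2$, some finite complex $X$ of dimension $(s+1)h$ has $\cat_\Am(X)=\dim X-d$ and $\hgt_\Am(X)\leq h$.
\end{enumerate}
\end{theorem*}

Asphericity does not restore equality, even one step below the top value.

\begin{theorem*}[Theorem \ref{thm:aspherical}]
For each $n\geq7$ there is a finite aspherical complex of dimension $n$ with amenable category $n-1$ on which $\omega_\Am^{n-1}=0$. The difference $\cat_\Am-\hgt_\Am$ is unbounded on finite aspherical complexes.
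\end{theorem*}

We then settle both monotonicity problems in all remaining dimensions.

\begin{theorem*}[Theorems \ref{thm:ammono} and \ref{thm:rudyak}]\leavevmode
\begin{enumerate}[a)]
\item For each $n\geq5$ there is a map $M\to N$ of degree one between closed $n$-manifolds with $\cat(M)\leq n-2$ and $\cat(N)\geq n-1$.
\item For all $3\leq c<n$ there is a map $M\to N$ of degree one between closed $n$-manifolds with $\cat_\Am(M)<c=\cat_\Am(N)$.
\end{enumerate}
\end{theorem*}

For $n=5$ the manifold $N$ in a) is a quotient of $S^2\times S^3$ by an explicit free involution. The proof of a) uses only Lemmas \ref{lem:chain} and \ref{lem:degone} and Subsection \ref{ssec:LS}. No weakened form of monotonicity holds either.

\begin{theorem*}[Theorem \ref{thm:unbounded}]
For each $c\geq3$ there are maps $M\to N$ and $M'\to N'$ of degree one between closed stably parallelizable manifolds, with $M$ and $N$ simply connected, such that
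$$\cat(M)\leq12,\quad\cat(N)\geq c,\qquad\cat_\Am(M')\leq2,\quad\cat_\Am(N')=c.$$
\end{theorem*}

Two matters remain open. We do not know whether the logarithm above is necessary. We also do not know whether $\hgt_\Am=\cat_\Am$ for closed aspherical \emph{manifolds}, so the question of \cite[Remark 6.8]{EM} is answered here only with finite aspherical complexes in place of manifolds.

\subsection*{Overview of the article}
Section 1 describes heights by chain maps and provides a lower bound for amenable category that detects more than cohomology does. In Section 2 we prove the upper bound and discuss its sharpness. Section 3 contains the aspherical examples, and Section 4 treats maps of degree one.

\subsection*{Notation and conventions}
All categories are reduced. We write $X_k$ for the $k$-skeleton of $X$, $\wt X$ for its universal cover and $C_*$ for cellular chains. The trivial family is denoted by $\{1\}$. Outside Section 3 manifolds are smooth, and those between which we consider maps of degree one are connected and oriented. A map is \emph{essential} if it is not null-homotopic.

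\section{Heights of relative Berstein classes}

\subsection{Definition and basic notions}
Let $I_\FF$ be the kernel of the augmentation $\bigoplus_{H\in\FF}\ZZ[G/H]\to\ZZ$. This extension defines a class in $H^1(G;I_\FF)$, and $\omega_\FF$ denotes its pullback to $X$. Let $E_\FF G$ be a classifying space for $\FF$ and let $u\colon\wt X\to E_\FF G$ be a cellular $G$-map. By an \emph{$\FF$-complex} we mean a $G$-CW complex with isotropy groups in $\FF$. We use two known facts.

\begin{enumerate}
\item[(C)] We have $\cat_\FF(X)\leq k$ if and only if $u$ is $G$-homotopic to a map into $(E_\FF G)_k$ \cite[Proposition 7.5]{CLM}. Equivalently, there is a $G$-map from $\wt X$ to an $\FF$-complex of dimension at most $k$.
\item[(U)] For $k\geq1$ we have $\omega_\FF^k=0$ if and only if
$u^*\colon H^k(\Hom_{\ZZ[G]}(C_*(E_\FF G),A))\to H^k(X;A)$
vanishes for every $\ZZ[G]$-module $A$ \cite[Proposition 2.10 and Section 5.1]{EM}.
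\end{enumerate}

The following chain-level analogue of (C) appears for group homomorphisms in \cite{DD}.

\begin{lemma}\label{lem:chain}
We have $\hgt_\FF(X)\leq k$ if and only if there is an augmentation-preserving $G$-chain map $C_*(\wt X)\to C_*(Y)$ for some $\FF$-complex $Y$ of dimension at most $k$. In that case one can take $Y=(E_\FF G)_k$.
\end{lemma}

\begin{proof}
The complex $C_*(\wt X)$ is free and $C_*(E_\FF G)$ is acyclic, so all augmentation-preserving $G$-chain maps between them are homotopic. If one of them factors through $C_*(Y)$, then $u^*$ vanishes in degree $k+1$, and $\omega_\FF^{k+1}=0$ by (U).

Conversely, let $Z$ be the module of reduced $k$-cycles of $E_\FF G$. The boundary $\partial\colon C_{k+1}(E_\FF G)\to Z$ is a cocycle. If $\omega_\FF^{k+1}=0$, then (U) gives a $G$-map $\psi\colon C_k(\wt X)\to Z$ with $\partial u_{k+1}=\psi\partial$. The maps $u_0,\dots,u_{k-1},u_k-\psi,0,0,\dots$ form the required chain map.
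\end{proof}

\begin{corollary}\label{cor:basic}
We have $\hgt_\FF(X)\leq\cat_\FF(X)$, $\hgt_\FF(X)\leq\hgt_{\{1\}}(X)$ and
$$\hgt_\Am(X\times X')\leq\hgt_\Am(X)+\hgt_\Am(X').$$
\end{corollary}

\begin{proof}
The first two inequalities are immediate from Lemma \ref{lem:chain} and (C). For the third, take the tensor product of the two chain maps. A product of two amenable groups is amenable.
\end{proof}

\subsection{Lower bounds from hyperbolic manifolds}
A \emph{test manifold} is a product of closed orientable hyperbolic manifolds of dimensions $2$ and $3$. Test manifolds exist in every dimension $c\geq2$, and they are aspherical and stably parallelizable. For a test manifold $B$ of dimension $c$ we let $\kappa_B\colon B\to S^c$ be a map of degree one.

\begin{lemma}\label{lem:test}
Let $B$ be a test manifold of dimension $c$ and let $f\colon X\to B$ be a map such that $\pi_1(f)(H)$ is amenable for all $H\in\FF$. If $\kappa_Bf$ is essential, then $\cat_\FF(X)\geq c$. Equality holds if $\ker\pi_1(f)\in\FF$.
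\end{lemma}

\begin{proof}
Put $\Gamma=\pi_1(B)$ and assume first that $B$ is hyperbolic. Every non-trivial amenable subgroup of $\Gamma$ is cyclic and preserves exactly one geodesic of $\wt B$. Attaching a cone to each such geodesic therefore gives a model $Y\supset\wt B$ of $E_\Am\Gamma$, as in \cite{JPL}. The quotient $Y/\Gamma$ arises from $B$ by attaching $2$-cells, so $\kappa_B$ extends to $Y/\Gamma$. For a general $B$ take the product $Y$ of these models. It is a model of $E_\Am\Gamma$, because a subgroup of a product is amenable if and only if its projections are. The smash product of the extensions extends $\kappa_B$ to $Y/\Gamma$.

Suppose that $\cat_\FF(X)<c$. By (C) there is a $G$-map from $\wt X$ to an $\FF$-complex $Y'$ with $\dim Y'<c$. By the hypothesis on $\FF$ there is a $\pi_1(f)$-equivariant map $Y'\to Y$. The composite is equivariantly homotopic to the lift of $f$, since $\wt X$ is free and $Y$ is contractible. Hence $\kappa_Bf$ factors up to homotopy through $Y'/G$ and is null-homotopic. The last claim follows by applying (C) to the lift $\wt X\to\wt B$.
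\end{proof}

\section{$\FF$-categories below the dimension}

\subsection{The upper bound}
We recall a standard way of covering a simplicial complex $X$ of dimension $n$. For $\Lambda\subset\{0,\dots,n\}$, consider the full subcomplex of the barycentric subdivision spanned by the barycentres of the simplices with dimension in $\Lambda$. It has dimension less than $|\Lambda|$ and is a deformation retract of its open star $U_\Lambda$. If $\Lambda$ runs through a partition of $\{0,\dots,n\}$, then the sets $U_\Lambda$ cover $X$.

\begin{theorem}\label{thm:main}
Let $X$ be a connected CW complex of dimension $n$, let $\FF$ be a family of subgroups of $\pi_1(X)$ and let $k\geq3$. If $\omega_\FF^k=0$, then
$$\cat_\FF(X)\leq n-\Big\lfloor\frac{n+1}{k+1}\Big\rfloor.$$
Equivalently, $\cat_\FF(X)<(d+1)k$, where $d=n-\cat_\FF(X)$.
\end{theorem}

\begin{proof}
By homotopy invariance we may assume that $X$ is simplicial. The first step is the argument of \cite[Theorem 5.4]{EM}. The skeleton $J=(E_\FF G)_{k-1}$ is $(k-2)$-connected and $k\geq3$, so $\pi_{k-1}(J)$ is the module of $(k-1)$-cycles. The obstruction cocycle for extending $u\colon\wt X_{k-1}\to J$ over $\wt X_k$ is $\partial u_k$, which is a coboundary by (U). So there is a $G$-map $\wt X_k\to J$. By (C), $X_k$ is covered by $k$ open sets whose fundamental groups map into members of $\FF$.

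Write $n+1=t(k+1)+r$ with $0\leq r\leq k$. Partition $\{0,\dots,n\}$ into $t$ sets with $k+1$ elements and $r$ singletons. If $|\Lambda|=k+1$, then the inclusion of $U_\Lambda$ is homotopic to a map into $X_k$. Pulling back the cover of $X_k$, we cover $U_\Lambda$ by $k$ open sets whose fundamental groups map into members of $\FF$. If $|\Lambda|=1$, then the components of $U_\Lambda$ are contractible. In total we have used $tk+r=n+1-t$ sets.

Finally, $t\leq d$ is equivalent to $n+1<(d+1)(k+1)$, that is, to $n-d<(d+1)k$.
\end{proof}

\begin{remark}
The hypothesis $k\geq3$ cannot be dropped. Let $X$ be a $2$-complex with $G=\ZZ/6$ and let $\FF$ be the family of proper subgroups. The augmentation splits since $\FF$ contains subgroups of coprime indices, so $\omega_\FF=0$. A $G$-map from $\wt X$ to a one-dimensional $\FF$-complex would lift to a $G$-map to a tree without a fixed point. This is impossible for a finite group, so $\cat_\FF(X)=2$.
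\end{remark}

\subsection{Sharpness in codimension one}
The use of the Hopf element in the next proof goes back to an example of D.~Bolotov \cite{Bol}. We use surgery below the middle dimension in the following form \cite[Theorem 1.2]{Wall}: a map from a closed stably framed $n$-manifold to a connected finite complex is framed bordant to a $\lfloor n/2\rfloor$-connected map.

\begin{prop}\label{prop:codim1}
Let $n\geq4$ and let $B$ be a test manifold of dimension $n-1$. There are a closed stably parallelizable $n$-manifold $N$ and a map $f\colon N\to B$ such that $\pi_1(f)$ is an isomorphism, $\kappa_Bf$ is stably essential and $\hgt_{\{1\}}(N)\leq\lceil n/2\rceil$. In particular, $\cat_\Am(N)=n-1$ and $\hgt_\Am(N)\leq\lceil n/2\rceil$.
\end{prop}

\begin{proof}
Frame $B\times S^1$ using the Lie framing of the circle. The projection to $B$ is framed bordant to a $q$-connected map $f\colon N\to B$, where $q=\lfloor n/2\rfloor\geq2$. The class of $\kappa_Bf$ in the reduced framed bordism group $\wt\Omega^{\mathrm{fr}}_n(S^{n-1})=\pi_1^s$ is $\eta\neq0$. So $\kappa_Bf$ is stably essential.

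Let $\omega$ be the Berstein class of $B$ for the trivial family, and put $k=n-q+1$. Since $f_*[N]\in H_n(B)=0$, we have
$$f_*(f^*\omega^k\cap[N])=\omega^k\cap f_*[N]=0.$$
The map $f_*$ is injective in degree $n-k=q-1$ for all local coefficients. Poincar\'e duality gives $f^*\omega^k=0$. The last claim follows from Lemma \ref{lem:test} and Corollary \ref{cor:basic}.
\end{proof}

\subsection{Sharpness in higher codimension}
Let $ku$ be connective complex K-theory with Bott class $\beta\in\pi_2(ku)$. For a spectrum $R$ put $D_j(R)=(R^{\wedge j})_{h\Sigma_j}$. Let $a_j=2^{\nu(j)+1}-1$, where $\nu$ is the $2$-adic valuation.

\begin{lemma}\label{lem:exponent}
Let $R$ be a connective $H\ZZ$-module with an action of a group $\Gamma$. Then $\beta^{a_j}$ annihilates $(ku/2)_*(D_j(R)_{h\Gamma})$ for every $j\geq1$.
\end{lemma}

\begin{proof}
Consider the ring spectrum $T_j=(ku\wedge H\ZZ^{\wedge j})^{h\Sigma_j}$. We first show by induction that
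\begin{equation}\label{eq:beta}
\beta^{2j-1}\in2\pi_*(T_j).
\end{equation}
The $j$-th smash power of a class $x\in\pi_2(ku\wedge H\ZZ)$, followed by the multiplication of $ku$, is a $\Sigma_j$-map $S^{\CC^j}\to ku\wedge H\ZZ^{\wedge j}$. The Thom isomorphism for the permutation representation $\CC^j$ turns it into a class $P(x)\in\pi_{2j}(T_j)$. The class $P(\beta)$ comes from $ku^{-2j}(B\Sigma_j)=\beta^j\cdot ku^0(B\Sigma_j)$ and restricts to $\beta^j$ over a point. Hence it is a unit multiple of $\beta^j$.

The class $\beta$ is represented by $\CC P^1$, whose Hurewicz image in $H_2(MU)$ is divisible by $2$. So $\beta=2b$ in $\pi_2(ku\wedge H\ZZ)$, and $P(\beta)=P(2)P(b)$. Here $P(2)$ is the class of the $\Sigma_j$-set $\{0,1\}^j$, so that
$$P(2)=2+\sum_{0<l<j}\tr_{\Sigma_l\times\Sigma_{j-l}}^{\Sigma_j}(1).$$
The ring $(ku\wedge H\ZZ^{\wedge j})^{h(\Sigma_l\times\Sigma_{j-l})}$ is an algebra over $T_l$ and over $T_{j-l}$. As $2\min\{l,j-l\}-1\leq j-1$, the class $\beta^{j-1}$ is divisible by $2$ in this ring by induction. The projection formula shows that $\beta^{j-1}P(2)\in2\pi_*(T_j)$. Since $\beta^j$ is a multiple of $P(2)$, this proves \eqref{eq:beta}.

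Now put $q=2^{\nu(j)}$. The subgroup $\Sigma_q\times\Sigma_{j-q}$ has odd index in $\Sigma_j$. By transfer, the group in the statement is a quotient of $(ku/2)_*((R^{\wedge j})_{h(\Sigma_q\times\Sigma_{j-q}\times\Gamma)})$. This is a $\pi_*(T_q)$-module, and it is killed by $2$ because $2$ acts trivially on $ku/2$. By \eqref{eq:beta} it is killed by $\beta^{2q-1}$.
\end{proof}

\begin{theorem}\label{thm:sharp}
Let $s\geq1$, put $d=2(a_1+\dots+a_s)$ and let $h\geq d+2$. There is a finite complex $X$ of dimension $n=(s+1)h$ with $\cat_\Am(X)=n-d$ and $\hgt_\Am(X)\leq h$. Moreover, $d\leq2s(1+\log_2s)$.
\end{theorem}

\begin{proof}
The estimate for $d$ follows from $a_1+\dots+a_s=\sum_{i\geq0}2^i\lfloor s/2^i\rfloor$. Let $B$ be a test manifold of dimension $c=n-d$, and put $\Gamma=\pi_1(B)$ and $J=\wt B_h$.

For an $H\ZZ$-module $U$ with a map $U\to H\ZZ$, let $F(U)$ be the fibre of $\Omega^\infty U\to\Omega^\infty H\ZZ$ over $1$, and let $R(U)$ be the fibre of $U\to H\ZZ$. Consider the Taylor tower $(P_j)$ of the functor $U\mapsto\Sigma^\infty_+F(U)$. Its bottom term $P_0$ is the sphere spectrum. On pointed objects $U=H\ZZ\vee R$ the functor is $\Sigma^\infty_+\Omega^\infty R$. Its layers there are $D_j(R)$, and the tower converges for connected $R$, see \cite{AK}. Homogeneous functors are determined by their restrictions to pointed objects, see \cite[Section 4]{Goo} and \cite[Section 6.1.2]{Lur}. Hence the $j$-th layer is $D_j(R(U))$, naturally in $U$.

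We apply this to the $\Gamma$-object $U=H\ZZ\wedge J_+$ and write $F=F(U)$ and $R=R(U)$. Non-equivariantly $U\simeq H\ZZ\vee R$ with $R\simeq\Sigma^hH(H_h(J))$. So $F$ is a $K(H_h(J),h)$, and the fibre of $\Sigma^\infty_+F\to P_s$ has no homotopy below degree $(s+1)h=n$.

Let $p\colon E=F_{h\Gamma}\to B$ be the projection, which is an isomorphism on fundamental groups. The natural $\Gamma$-map $J\to F$ is $(h+1)$-connected, and hence so is $B_h\simeq J_{h\Gamma}\to E$. Thus $H^{h+1}(E;A)=0$ for all local coefficients $A$, and $\hgt_\Am(E)\leq h$.

Let $x_0\in(ku/2)_c(B)=(ku/2)_c((P_0)_{h\Gamma})$ be the fundamental class given by a stable framing. Suppose that $x_{j-1}\in(ku/2)_*((P_{j-1})_{h\Gamma})$ has been chosen. Its boundary in $(ku/2)_*(D_j(R)_{h\Gamma})$ is killed by $\beta^{a_j}$ by Lemma \ref{lem:exponent}. So $\beta^{a_j}x_{j-1}$ lifts to a class $x_j$ on $(P_j)_{h\Gamma}$. The class $x_s$ has degree $c+d=n$, so it lifts to $(ku/2)_n(E)$ by the connectivity estimate.

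Since $ku/2$ is connective, this lift is carried by a finite subcomplex $X\subset E$ of dimension at most $n$. We enlarge $X$ so that it is connected with $\pi_1(X)\cong\Gamma$. The image of the lift in the reduced homology of $S^c$ is $\beta^{d/2}$ times a generator, which is non-zero. So $\kappa_Bp|_X$ is stably essential, and $\cat_\Am(X)=c$ by Lemma \ref{lem:test}. Taking a wedge with $S^n$, if necessary, makes the dimension equal to $n$ and changes neither invariant.
\end{proof}

\begin{remark}
These examples can be made aspherical if the family is allowed to vary. By \cite{Mau} there is a homology equivalence $X'\to X$ from a finite aspherical complex of the same dimension. Then $X'\to S^c$ is still stably essential. For the family $\FF$ of subgroups of $\ker(\pi_1(X')\to\Gamma)$, Lemma \ref{lem:test} gives $\cat_\FF(X')=n-d$. Since $\hgt_{\{1\}}(X)\leq h$, Lemma \ref{lem:chain} gives $\hgt_\FF(X')\leq h$.
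\end{remark}

\section{The amenable category of aspherical complexes}

\subsection{A gluing construction}
Let $L$ be a finite flag complex with vertex set $S$. Let $L_0\subset L$ be a full subcomplex which is a PL sphere of dimension $p-1\geq2$, and assume that
\begin{equation}\label{eq:onto}
H^{p-1}(L;\ZZ)\to H^{p-1}(L_0;\ZZ)\quad\text{is surjective.}
\end{equation}
Let $Z\subset[-1,1]^S$ be the union of the faces whose set of free coordinates is empty or a simplex of $L$. Define $Z_0\subset Z$ in the same way using $L_0$. Then $Z$ is a connected non-positively curved cube complex of dimension $\dim L+1$, and $Z_0$ is a locally convex closed PL $p$-manifold, see \cite[Section 1.2]{Dav}. In particular $Z$ and the components of $Z_0$ are aspherical, and the latter are $\pi_1$-injective in $Z$.

The open star of the vertex $v=(1,\dots,1)$ is an open cone on $L$. Collapsing its complement gives a map $(Z,Z_0)\to(\Sigma L,\Sigma L_0)$. By the natural stable splitting of \cite[Theorem 2.10]{BBCG}, there are compatible stable sections $\sigma\colon\Sigma L\to Z$ and $\sigma_0\colon\Sigma L_0\to Z_0$. Write $(\sigma_0)_*[\Sigma L_0]=\sum n_i[P_i]$, where the $P_i$ are distinct oriented components of $Z_0$ and $n_i>0$. The component containing $v$ has coefficient $1$. Let $P$ be the disjoint union of $n_i$ copies of $P_i$ for all $i$.

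Choose $r\geq\max\{1,\dim L+1-p\}$ and put
$$m=p+r+1,\qquad Q=T^r\times P,\qquad V=T^r\times Z.$$
Let $g\colon Q\to V$ be the obvious map. The class $g_*[Q]$ is the Hurewicz image of the stable map
\begin{equation}\label{eq:y}
S^{m-1}=S^r\wedge\Sigma L_0\longrightarrow S^r\wedge\Sigma L\longrightarrow V_+,
\end{equation}
whose second arrow is the product of $\sigma$ with a stable fundamental class of $T^r$.

Let $B$ be a test manifold of dimension $m$. The connected sum $W_0$ of $B$ with all components of $D^2\times T^{r-1}\times P$ has boundary $Q$. Relative hyperbolization, see \cite{DJW} and \cite[Section 4]{Bel}, yields a compact connected oriented aspherical PL manifold $W$ with $\partial W=Q$, whose boundary components are $\pi_1$-injective, and a map $W/Q\to W_0/Q$ of degree one. We put
$$X:=V\cup_gW.$$
This is a graph of aspherical spaces with injective edge groups, so $X$ is a finite aspherical complex. Let $f\colon X\to B$ be the composite $X\to X/V=W/Q\to W_0/Q\to B$. The map $W/Q\to B$ has degree one.

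\begin{lemma}\label{lem:height}
We have $\hgt_\Am(X)\leq m-1$.
\end{lemma}

\begin{proof}
The group $\pi_1(V)$ acts on $\wt Z$ with abelian isotropy groups, and $\dim Z\leq m-1$. Hence the equivariant map $\wt V\to E_\Am\pi_1(X)$ factors up to equivariant homotopy through $\wt Z$, and $\omega_\Am^m$ vanishes on $V$. It therefore suffices to show that for all local coefficients $A$ the map
$$\delta\colon H^{m-1}(V;A)\to H^m(X,V;A)\cong H^m(W,Q;A)\cong H_0(W;A)$$
is surjective. Let $U\subset V$ be the product of an open disc in $T^r$ with the open star of $v$. Then $U$ is contractible and $g^{-1}(U)$ is a single open ball in $Q$. The restriction $H_c^{m-1}(U;\ZZ)\to H_c^{m-1}(g^{-1}(U);\ZZ)$ is the map \eqref{eq:onto}, so some class $\alpha$ restricts to the generator. For $a$ in the fibre of $A$, extend $\alpha\otimes a$ by zero to $V$. Its image under $\delta$ corresponds to a point of $W$ with coefficient $\pm a$. As $W$ is connected, these classes exhaust $H_0(W;A)$.
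\end{proof}

\subsection{Separating height and category}

\begin{theorem}\label{thm:aspherical}\leavevmode
\begin{enumerate}[a)]
\item For each $n\geq7$ there is a finite aspherical complex $X$ of dimension $n$ with $\cat_\Am(X)=n-1$ and $\omega_\Am^{n-1}=0$.
\item There is a finite aspherical complex $X$ with $\cat_\Am(X^j)\geq\hgt_\Am(X^j)+j$ for all $j\geq1$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) Let $(L,L_0)$ be the barycentric subdivision of a PL triangulation of $(\CC P^2,\CC P^1)$, and let $r=n-5$. Then $m=n-1$ and $\dim X=n$. By Lemma \ref{lem:height} and Theorem \ref{thm:main}, we have $\omega_\Am^{n-1}=0$ and $\cat_\Am(X)\leq n-1$.

Suppose that $\kappa_Bf$ is null-homotopic. Then the class of the degree-one map $X/V\to S^m$ in stable cohomotopy is the coboundary of a stable map $V_+\to S^{m-1}$. This map has degree $\pm1$ on $g_*[Q]$. Composing it with \eqref{eq:y} shows that $\CC P^1$ is a stable retract of $\CC P^2$, which is excluded by $Sq^2$. So $\cat_\Am(X)\geq n-1$ by Lemma \ref{lem:test}.

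b) Let $K_*$ be periodic complex K-homology with coefficients in $\ZZ/3$. By \cite{AH}, $\wt K_*(K(\ZZ,3))=0$. So there is a finite subcomplex $L$ of a $K(\ZZ,3)$, containing the bottom sphere $L_0=S^3$, such that $\wt K_*(L_0)\to\wt K_*(L)$ is zero. It satisfies \eqref{eq:onto}, and we may triangulate it as required. Construct $X$ from this pair, with $p=4$.

An oriented PL bordism class of degree $4$ in a connected space is determined by its homology class and its signature. Each $P_i$ has signature zero, since reflection in a coordinate belonging to $L_0$ reverses its orientation. Hence $P\to Z$ represents the image of the stable class $\Sigma L_0\to Z$ in bordism. Consequently $g\colon Q\to V$ represents the image of \eqref{eq:y}.

Sullivan's orientation \cite[Chapter 5]{MM} gives a transformation of homology theories $\Omega^{PL}_*\to K_*$ preserving the unit. Let $[W]\in K_m(X,V)$ be the image of the bordism class of $W$. Its boundary is the image of \eqref{eq:y} in $K_{m-1}(V)$, which is zero by the choice of $L$. So $[W]$ lifts to a class $x\in K_m(X)$, and $\kappa_Bf$ maps $x$ to a generator of $\wt K_m(S^m)$. The $j$-fold cross product of $x$ then shows that $X^j\to B^j\to S^{jm}$ is essential. Lemma \ref{lem:test} gives $\cat_\Am(X^j)\geq jm$, while $\hgt_\Am(X^j)\leq j(m-1)$ by Lemma \ref{lem:height} and Corollary \ref{cor:basic}.
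\end{proof}

\begin{remark}
By \cite[Corollary 5.9 and Proposition 6.5]{EM}, the comparison maps from bounded cohomology with dual coefficients vanish in all degrees above $\hgt_\Am$. They therefore do not determine the amenable category of these complexes.
\end{remark}

\section{Applications to degree-one maps between manifolds}

\subsection{Realizing heights by maps of degree one}
We will use the following elementary surgery. Let $n\geq4$ and let $P$ be a connected complex with finitely presented fundamental group. Then any map from a closed oriented $n$-manifold to $P$ is oriented bordant, by surgeries on points and circles, to a map from a connected manifold that is an isomorphism on $\pi_1$. The same holds for framed bordism.

\begin{lemma}\label{lem:degone}
Let $N$ be a closed connected oriented manifold of dimension $n\in\{4,5\}$ with $\hgt_{\{1\}}(N)\leq k$, where $k\geq2$. There is a map $M\to N$ of degree one with $\cat_{\{1\}}(M)\leq k$.
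\end{lemma}

\begin{proof}
Put $G=\pi_1(N)$, $J=(EG)_k$ and $P=\wt N\times_GJ$. As $J$ is simply connected, $\pi_1(P)=G$. Let $\varphi\colon C_*(\wt N)\to C_*(J)$ be a chain map as in Lemma \ref{lem:chain} and let $\Delta$ be an equivariant diagonal approximation for $\wt N$. On coinvariants, $(1\otimes\varphi)\Delta$ induces a right inverse of $H_*(P)\to H_*(N)$. So $[N]$ lifts to $H_n(P;\ZZ)$.

Integral homology classes of degree at most $5$ are represented by closed oriented manifolds \cite{Thom}. We represent the lift by a map $M\to P$ which is an isomorphism on $\pi_1$. The composite $M\to N$ has degree one. The map $M\to P\to J/G$ is an isomorphism on $\pi_1$, so $\cat_{\{1\}}(M)\leq k$ by (C).
\end{proof}

\begin{theorem}\label{thm:ammono}
For all $3\leq c<n$ there is a map $M\to N$ of degree one between closed $n$-manifolds with $\cat_\Am(M)<c=\cat_\Am(N)$.
\end{theorem}

\begin{proof}
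For $(n,c)=(4,3)$ and $(5,4)$ let $N$ be the manifold of Proposition \ref{prop:codim1}. Its height for the trivial family is at most $\lceil n/2\rceil=c-1$, so Lemma \ref{lem:degone} provides $M$.

Now multiply $M$, $N$ and $B$ by a hyperbolic surface $\Sigma$. Since $\kappa_\Sigma$ has a stable section, the map $N\times\Sigma\to S^{c+2}$ is again stably essential. So $\cat_\Am(N\times\Sigma)=c+2$ by Lemma \ref{lem:test}, while $\cat_\Am(M\times\Sigma)\leq c+1$ by (C). Iterating, we obtain all pairs with $n=c+1$. Finally, multiplying by a sphere of positive dimension raises $n$ and does not change amenable categories.
\end{proof}

\subsection{The case of LS category}\label{ssec:LS}
Write the points of $\RR^4$ as $x=(x_0,x')$ with $x'=(x_1,x_2,x_3)$, and put $\bar x=(x_0,-x')$. Consider the Stiefel manifold
$$V=\{(x,y)\in\RR^4\times\RR^4\mid|x|=|y|=1,\ \langle x,y\rangle=0\}\cong S^3\times S^2.$$
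The involution $\tau(x,y)=(\bar x,\bar y)$ acts freely on $V$. We put $N:=V/\tau$ and let $\lambda$ be the real line bundle of the double cover $V\to N$. Sections of $k\lambda$ are maps $s\colon V\to\RR^k$ with $s\circ\tau=-s$. The three equations defining $V$ are $\tau$-invariant, so
\begin{equation}\label{eq:tangent}
TN\oplus\RR^3\cong6\lambda\oplus\RR^2.
\end{equation}
In particular $N$ is orientable. The rotations
$$\rho_t(x,y)=(x\cos t+y\sin t,\ y\cos t-x\sin t)$$
commute with $\tau$. They form an isotopy of $(N,\lambda)$ from the identity to $\rho_\pi(x,y)=(-x,-y)$.

\begin{lemma}\label{lem:Nheight}
We have $\hgt_{\{1\}}(N)\leq2$.
\end{lemma}

\begin{proof}
Since $\pi_1(N)=\ZZ/2$, the module $I_{\{1\}}$ is the sign representation, and $\omega_{\{1\}}^3$ is the twisted Euler class of $3\lambda$. The section $s(x,y)=x'$ is transverse to zero. Its zero set consists of the two projective planes $R_\pm$ on which $x_0=\pm1$. The Euler class is the sum of their dual classes, where $ds$ provides the twisted coorientations. The isotopy $\rho_t$ carries $R_+$ to $R_-$, and $s\circ\rho_\pi=-s$. As $-\mathrm{id}$ reverses the orientation of $\RR^3$, the two classes cancel.
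\end{proof}

The next proof uses a low-dimensional case of the stable Euler class, of the kind S.~Stolz \cite{Sto} used to compute the level of real projective spaces. We give a direct argument.

\begin{lemma}\label{lem:Ncat}
For every $j\geq0$ we have $\cat(N\times T^j)\geq4+j$.
\end{lemma}

\begin{proof}
Put $N'=N\times T^j$. Consider closed one-dimensional submanifolds $C\subset N'$ whose normal bundle is identified with $4\lambda\oplus\RR^j$, up to bordism in $N'\times[0,1]$. We define a bordism invariant $\mu(C)\in\ZZ/4$.

By \eqref{eq:tangent}, $TC$ is stably identified with $2\lambda|_C$. In particular $C$ is oriented. Give each component of $C$ its bounding spin structure, which induces a spin structure on $2\lambda|_C$. The structure group of $2\lambda$ is $\{\pm1\}\subset SO(2)$, whose preimage in $\mathrm{Spin}(2)$ is cyclic of order $4$. So a spin structure on $2\lambda$ is the same as a lift of the double cover to a principal $\ZZ/4$-bundle. Let $\mu(C)$ be the sum of the holonomies of this bundle along the components of $C$.

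A bordism is a compact oriented surface whose tangent bundle is stably identified with $2\lambda$. Capping off with discs shows that it has a spin structure inducing the bounding one on every boundary circle. So the $\ZZ/4$-bundle extends over it, and $\mu$ is a bordism invariant. Note that $\mu$ is odd on a circle along which $\lambda$ is non-trivial.

Fix a point $z$ in the top cell of $T^j$. Let $s$ be the section $(x',y_1)$ of $4\lambda$ and let $\theta\colon N'\to T^j$ be the projection. The set $\{s=0,\ \theta=z\}$ is cut out transversely. It consists of two circles $C_\pm$, given by
$$x=(\pm1,0,0,0),\qquad y=(0,0,y_2,y_3).$$
The bundle $\lambda$ is non-trivial along both. The isotopy $\rho_t$ carries $C_+$ to $C_-$, and $s\circ\rho_\pi=-s$. This time $-\mathrm{id}$ is joined to the identity in $SO(4)$, so $C_+$ and $C_-$ are bordant together with their normal structures. Hence
$$\mu(C_+\sqcup C_-)=2\mu(C_+)=2\neq0.$$

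Suppose that $\cat(N')\leq3+j$. By (C), the classifying map $N'\to\RR P^\infty\times T^j$ can be deformed into the $(3+j)$-skeleton. That skeleton meets $\RR P^\infty\times\{z\}$ in $\RR P^3\times\{z\}$, where the first four coordinates form a nowhere vanishing section of four times the tautological bundle. We obtain a section $s'$ of $4\lambda$ and a map $\theta'\simeq\theta$ with $\{s'=0,\ \theta'=z\}=\emptyset$. A generic homotopy from $(s,\theta)$ to $(s',\theta')$ yields a null-bordism of $C_+\sqcup C_-$, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:rudyak}
For each $n\geq5$ there is a map of degree one between closed $n$-manifolds whose domain has LS category at most $n-2$ and whose target has LS category at least $n-1$.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:degone} and \ref{lem:Nheight} there is a map $M\to N$ of degree one with $\cat_{\{1\}}(M)\leq2$. By (C), the classifying map $c_M$ then has LS category at most $2$. Dranishnikov's inequality \cite{Dra} states that
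$$\cat(X)\leq\frac{\cat(c_X)+\dim X}{2}$$
for every connected CW complex $X$ with classifying map $c_X\colon X\to B\pi_1(X)$. It gives $\cat(M)\leq7/2$, so $\cat(M)\leq3$. Now consider $M\times T^{n-5}\to N\times T^{n-5}$. The product inequality gives $\cat(M\times T^{n-5})\leq n-2$, and Lemma \ref{lem:Ncat} gives $\cat(N\times T^{n-5})\geq n-1$.
\end{proof}

\subsection{Unbounded differences}
The last construction uses fibrewise stabilization, which was applied to LS category in \cite{SST}. Let $\Gamma$ be a discrete group or the circle, and let $J$ be a simply connected $\Gamma$-CW complex. We regard the join $S^{l-1}*J$ as the quotient of $D^l\times J$ in which $\{w\}\times J$ is collapsed for each $w\in S^{l-1}$. Let $F_l(J)$ be the $\Gamma$-space of maps $D^l\to S^{l-1}*J$ that restrict to the inclusion on $S^{l-1}$. Suspension gives inclusions $F_l(J)\subset F_{l+1}(J)$. Their union $F(J)$ is weakly equivalent to $\Omega^\infty\Sigma^\infty J$, a simply connected infinite loop space.

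\begin{lemma}\label{lem:PT}
Let $N$ be a closed connected stably framed manifold, let $\widehat N\to N$ be a principal $\Gamma$-bundle and put $P=\widehat N\times_\Gamma J$. If there is a $\Gamma$-map $\widehat N\to F_l(J)$, then there is a map $M\to P$ from a closed stably framed manifold whose composite with $P\to N$ has degree one.
\end{lemma}

\begin{proof}
The $D^l$-coordinate of the $\Gamma$-map defines a map $\phi\colon N\times D^l\to D^l$ that equals the projection on the boundary. Over $\phi^{-1}(\operatorname{int}D^l)$, the $J$-coordinate defines a lift to $P$. Let $M$ be the preimage of a regular value near $0$ under a close smooth approximation of $\phi$. Then $M$ is closed, has a framed normal bundle and maps to $P$. Since $\phi$ is homotopic to the projection relative to the boundary, $M\to N$ has degree one.
\end{proof}

Let $\widehat Z$ be the profinite completion of a simply connected finite complex $Z$. We need two further facts.

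\begin{enumerate}
\item[(M)] If $p\colon E\to B$ is a fibration whose fibre is a simply connected infinite loop space, then $p^*\colon[B,\widehat Z]\to[E,\widehat Z]$ is bijective. Indeed, C.~McGibbon \cite{McG} deduced from Miller's theorem that the space of based maps from such a fibre to $\widehat Z$ is weakly contractible. Now write $E$ as the homotopy colimit of its fibres.
\item[(S)] For a CW complex $E$, the set $[E,\widehat Z]$ is the inverse limit of the sets $[X,\widehat Z]$ over the finite subcomplexes $X\subset E$, and these form an inverse system of compact Hausdorff spaces \cite[Section 3]{Sul}.
\end{enumerate}

For a connected finite simplicial complex $X$ and $q>\max\{\dim X,2\}$, let $N_q(X)$ be the boundary of a smooth regular neighbourhood of $X$ in $\RR^{2q+1}$. It is a closed stably parallelizable $2q$-manifold. By general position the retraction $N_q(X)\to X$ is $q$-connected, so it has a homotopy section.

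\begin{theorem}\label{thm:unbounded}
Let $c\geq3$.
\begin{enumerate}[a)]
\item There is a map $M\to N$ of degree one between closed stably parallelizable manifolds with $\cat_\Am(M)\leq2$ and $\cat_\Am(N)=c$.
\item There is a map $M\to N$ of degree one between closed simply connected stably parallelizable manifolds with $\cat(M)\leq12$ and $\cat(N)\geq c$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) Let $B$ be a test manifold of dimension $c$, put $\Gamma=\pi_1(B)$ and $J=\wt B_2$, and consider $p\colon E=F(J)_{h\Gamma}\to B$. The map $\kappa_B$ remains essential after completing $S^c$, as mod $2$ cohomology shows. By (M) and (S), $\kappa_Bp$ is essential on a finite subcomplex $X\subset E$. We enlarge $X$ so that it is connected with $\pi_1(X)\cong\Gamma$, and put $N=N_q(X)$. Then $N\to X\to S^c$ is essential, so $\cat_\Am(N)=c$ by Lemma \ref{lem:test}.

The map $N\to E$ gives a $\Gamma$-map $\wt N\to F(J)$, which lands in some $F_l(J)$ by compactness. Lemma \ref{lem:PT} provides a map $M\to\wt N\times_\Gamma J$, which we make an isomorphism on $\pi_1$ by framed surgery. Then $\wt M$ maps equivariantly to the free $2$-complex $J$, so $\cat_\Am(M)\leq2$.

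b) \emph{Step 1: a complex of large category.} Let $\Gamma=S^1$ act on $J=S^3$ by scalar multiplication, and consider $p\colon E=F(J)_{h\Gamma}\to\CC P^\infty$. Put $Z=\CC P^c$. We write $x$ for the generator of $H^2(\,\cdot\,;\ZZ/2)$ of $\CC P^\infty$, $Z$ and $\widehat Z$.

Suppose that every finite subcomplex $X\subset E$ admits a map to $Z$ that pulls $x$ back to $p^*x$. The classes in $[X,\widehat Z]$ with this property form non-empty closed subsets. By (S) there is a map $E\to\widehat Z$ pulling $x$ back to $p^*x$, and by (M) it factors through a map $\CC P^\infty\to\widehat Z$. The fibre of $p$ is $2$-connected, so $p^*x\neq0$, and the latter map pulls $x$ back to $x$. This is impossible, since $x^{c+1}$ vanishes on $\widehat Z$ but not on $\CC P^\infty$.

Hence there is a finite subcomplex $X\subset E$ whose circle bundle $Y\to X$ admits no $S^1$-map to $S^{2c+1}$. By construction there is an $S^1$-map $Y\to F_l(S^3)$ for some $l$. Put $Y'=Y*S^1$ and $X'=Y'/S^1$. The action on $Y'$ is free, and $X'$ is homotopy equivalent to a simply connected finite complex. If $\cat(X')\leq c$, then local trivializations and a partition of unity give an $S^1$-map $Y\subset Y'\to S^{2c+1}$. So $\cat(X')>c$.

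\emph{Step 2: a map of degree one.} There is an $S^1$-map $F_l(S^3)*S^1\to F_l(S^3*S^1)$. To define it, take a map $D^l\to S^{l-1}*S^3$ and a point $z\in S^1$. First slide the $S^3$-coordinate of the map along the join lines to $z$, and then deform its $D^l$-coordinate linearly to the identity. The end of this path depends only on $z$, as required. We obtain an $S^1$-map $Y'\to F_l(S^5)$.

Put $N=N_q(X')$. It is simply connected and dominates $X'$, so $\cat(N)>c$. Put $P'=Y'\times_{S^1}S^5$ and let $P\to N$ be the pullback of the sphere bundle $P'\to X'$. By Lemma \ref{lem:PT} and surgery below the middle dimension, there is a $q$-connected map $M\to P$ from a closed stably parallelizable manifold such that $M\to N$ has degree one. The composite $M\to P'$ is $q$-connected as well, and $M$ is simply connected.

\emph{Step 3: the category of $M$.} The space $P'$ is also a bundle over $S^5/S^1=\CC P^2$, with fibre $Y'\simeq\Sigma^2Y$. The bundle is trivial over the three affine charts, and $\cat(Y')\leq1$. So $P'$ is covered by six open sets that are contractible in $P'$.

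Triangulate $M$ and consider the three sets $U_\Lambda$ of Section 2 for
$$\Lambda=\{0,\dots,q-1\},\qquad\Lambda=\{q\},\qquad\Lambda=\{q+1,\dots,2q\}.$$
The middle one is contractible in $M$. Each of the other two deformation retracts to a complex of dimension at most $q-1$. Such a complex is covered by six open subsets that are null-homotopic in $P'$. Since $M\to P'$ is $q$-connected, these subsets are null-homotopic in $M$. We have covered $M$ by $6+1+6$ open sets that are contractible in $M$, so $\cat(M)\leq12$.
\end{proof}

\begin{remark}
The map in a) is an isomorphism on $\pi_1$ and injective in cohomology with local coefficients, so $\hgt_\Am(N)\leq2$. Thus, in contrast to Theorem \ref{thm:main}, no function of the height alone bounds the amenable category of closed manifolds.
\end{remark}

\end{document}
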